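# A variable smoothing algorithm for computing the geometric median in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the minimization of a weighted sum of the Euclidean distances to $n$ points of $\mathbb R^d$. We smooth the distances and reduce the smoothing parameter by a factor $\kappa$ in every iteration. For $\kappa=2$ this gives a deterministic algorithm which reaches relative accuracy $\varepsilon$ with $O(nd\ln\frac1\varepsilon)$ operations. With random sampling, $\kappa$ can be a fixed power of $n$, and accuracy $n^{-\gamma}$ is reached with $O(\gamma^2nd)$ expected operations. A matching lower bound shows that the complexity of the problem is $\Theta(nd)$ for every fixed $\gamma>1$. The best previous bound known to us in this range, due to Cohen, Lee, Miller, Pachocki and Sidford, is $O(nd\ln^3\frac n\varepsilon)$ and uses randomization.

## 1 Introduction

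The subject of this paper is the computational complexity of the geometric median, or Fermat–Weber, problem

$$\min_{x\in\mathbb R^d}\ \sum_{i=1}^n w_i\,|x-a_i|, \tag{1}$$

where $a_1,\dots,a_n\in\mathbb R^d$ and $w_1,\dots,w_n>0$. Its solution cannot in general be expressed by radicals [1], so one asks for a point whose objective value is at most $1+\varepsilon$ times the optimal one. Classical approaches include Weiszfeld's iteration [13] and interior point methods [14]. Cohen, Lee, Miller, Pachocki and Sidford [5] gave a randomized path-following algorithm with running time $O(nd\ln^3\frac n\varepsilon)$ and, for equal weights, a sampling algorithm with running time $O(d\varepsilon^{-2})$. The latter is linear in the input size $nd$ only when $\varepsilon$ is at least of order $n^{-1/2}$. To our knowledge, it has remained open whether higher accuracy can be obtained in linear time. We prove that every accuracy which is polynomial in $1/n$ can. We also give a deterministic algorithm with a single logarithmic factor for all $\varepsilon$.

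We start from the variable smoothing principle of Boţ and Hendrich [4], which builds on Nesterov's smoothing technique [12]. The parameter changes in every iteration, no smoothed problem is solved to high precision, and the analysis rests on inequalities between consecutive smoothed objectives. For general convex Lipschitz functions these inequalities are additive and lead to the rate $O(\frac{\ln k}{k})$. For (1), with the hyperbolic smoothing of [6] in place of the Moreau envelope, they become multiplicative. It then suffices to keep the smoothed objective, measured from the optimal value of (1), within a factor $2$ of its minimum. We show that the points with this property lie in a thin tube around a computable line. As a consequence, dividing the parameter by $\kappa$ leads to a problem whose difficulty is polynomial in $\kappa$, independently of the data and of the accuracy already reached.

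The closest earlier work is [5]. It also follows a path of smoothed problems, and the observation that only one direction is ill-conditioned and can be treated by a line search is due to its authors. Their parameter changes by a constant factor per iteration, with high-precision computations in between. Our subroutines use further known ideas: the Frequent Directions sketch [10, 7], selection by sampling as in Floyd and Rivest [2], and the variance-reduced gradient estimator of Johnson and Zhang [9]. That variance reduction gains more than a constant factor per pass on well-conditioned smooth sums was observed by Hannah, Liu, O'Connor and Yin [8].

Section 2 fixes the model of computation and collects three tools. Section 3 studies the smoothed problems and then presents the deterministic and the randomized algorithm. Section 4 contains the lower bound.

## 2 Preliminaries and problem formulation

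We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Euclidean inner product and norm, and $|I|$ for the length of an interval $I$. An *operation* is an arithmetic operation, a comparison or a square root on real numbers. Randomized algorithms may also draw uniform random numbers from $(0,1)$ at unit cost. All constants implied by $O(\cdot)$ are absolute.

The first tool is *weighted selection*. Given numbers $r_1,\dots,r_n$, weights $s_i>0$ and $0<\sigma\le\sum_is_i$, the largest $\bar r\in\{r_1,\dots,r_n\}$ with $\sum_{i:\,r_i\ge\bar r}s_i\ge\sigma$ can be found deterministically with $O(n)$ operations. One repeatedly halves the candidates with the linear-time median algorithm [3].

The second tool is the *projected stochastic gradient method* (see [11, Section 2.2]). Let $\Omega$ be a compact convex set in a Euclidean space with norm $\|\cdot\|$, contained in the ball of radius $R$ around $y_0\in\Omega$. Let $\Phi$ be convex and differentiable. Suppose that at each point of $\Omega$ one can draw an unbiased estimate of the derivative of $\Phi$ with dual norm at most $M$. Start at $y_0$ and use the step size $R/(M\sqrt T)$. Then the average $\bar y$ of the first $T$ iterates satisfies

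$$\mathbb E\,\Phi(\bar y)-\min_\Omega\Phi\le \frac{RM}{\sqrt T}. \tag{2}$$

With exact derivatives, (2) holds without the expectation.

The third tool is the smallest case of the Frequent Directions sketch [10, 7]. We include its proof.

**Lemma 1.** *Let $u_1,\dots,u_m\in\mathbb R^d$ be unit vectors, let $s_i>0$, and put $H=\sum_is_i(\mathrm{Id}-u_iu_i^T)$. A unit vector $v$ with $\langle v,Hv\rangle\le2\lambda_{\min}(H)$ can be computed deterministically with $O(md)$ operations.*

*Proof.* We maintain a matrix $\beta vv^T$ with $\beta\ge0$, initially zero. For $i=1,\dots,m$, the matrix $\beta vv^T+s_iu_iu_i^T$ has rank at most two. Let $\sigma_1\ge\sigma_2\ge0$ be its two leading eigenvalues, with $\sigma_2=0$ if the rank is one. Replace $v$ by a leading unit eigenvector and $\beta$ by $\sigma_1-\sigma_2$. This takes $O(d)$ operations and subtracts $\sigma_2$ times an orthogonal projector of rank two.

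Let $\Lambda$ be the sum of all the numbers $\sigma_2$ and let $S=\sum_is_i$. At the end, $\sum_is_iu_iu_i^T=\beta vv^T+Z$ with $0\preceq Z\preceq\Lambda\,\mathrm{Id}$ and $\operatorname{tr}Z=2\Lambda$. Taking traces gives $S=\beta+2\Lambda$. Hence $\lambda_{\min}(H)\ge S-\beta-\Lambda=\Lambda$ and $\langle v,Hv\rangle\le S-\beta=2\Lambda$. ∎

After normalizing the weights, the problem to be solved is

$$(P)\qquad F_*:=\min_{x\in\mathbb R^d}F(x),\qquad F(x):=\sum_{i=1}^nw_i|x-a_i|,\qquad\sum_{i=1}^nw_i=1.$$

Let $x_*$ be an optimal solution and $x_0:=\sum_iw_ia_i$. Since $|x_0-x_*|\le F_*$, the triangle inequality gives

$$F(x_0)\le2F_*,\qquad F(y)\ge|y-x_*|-F_*\quad\forall y\in\mathbb R^d. \tag{3}$$

If $F(x_0)=0$, there is nothing to do. We therefore assume that $F_*>0$.

## 3 The algorithm and its two variants

### 3.1 Smoothing the problem $(P)$

For $\mu>0$ we replace $|y|$ by

$$\sqrt{|y|^2+\mu^2}=\max_{|p|\le1}\Big\{\langle p,y\rangle+\mu\sqrt{1-|p|^2}\Big\}.$$

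The Moreau envelope used in [4] has $-\frac\mu2|p|^2$ as the last term. The present choice makes the smoothing error a measure of curvature, which is the content of Lemma 2(c) below. Put

$$r_i^\mu(x):=\sqrt{|x-a_i|^2+\mu^2},\qquad F_\mu(x):=\sum_iw_ir_i^\mu(x),\qquad S_\mu(x):=\sum_i\frac{w_i}{r_i^\mu(x)},$$

$$f_\mu:=F_\mu-F_*,\qquad G(\mu):=\min f_\mu,\qquad K_\mu:=\{x:\ f_\mu(x)\le2G(\mu)\}.$$

The set $K_\mu$ is convex and compact. Our algorithms keep the iterate in $K_\mu$ while $\mu$ decreases. They never need the values of $F_*$ or $G(\mu)$.

**Lemma 2.** *Let $\mu>0$, $\kappa\ge1$ and $x,z\in\mathbb R^d$.*

*(a) One has $0<G(\mu)\le\mu$ and*

$$f_{\mu/\kappa}\le f_\mu\le\kappa^2f_{\mu/\kappa},\qquad\kappa\,G(\mu/\kappa)\le G(\mu)\le\kappa^2G(\mu/\kappa).$$

*(b) One has*

$$\mu^2S_\mu(x)\le2f_\mu(x),\qquad\mu|\nabla F_\mu(x)|\le2f_\mu(x),\qquad f_\mu(x+z)\le\Big(1+\frac{|z|}\mu\Big)^2f_\mu(x).$$

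*(c) If $x\in K_\mu$, then $\frac14G(\mu)\le\mu^2S_\mu(x)\le4G(\mu)$.*

*(d) If $x^\circ$ minimizes $F_\mu$ and $L\ge2$, then $\{f_\mu\le LG(\mu)\}\subseteq x^\circ+(L-1)(K_\mu-x^\circ)$.*

*Proof.* (a) We have

$$f_\mu(x)=F(x)-F_*+\sum_i\frac{w_i\,\mu^2}{r_i^\mu(x)+|x-a_i|}. \tag{4}$$

Thus $f_\mu>0$, $f_\mu(x_*)\le\mu$, and $f_\mu(x)/\mu^2$ is nonincreasing in $\mu$. Clearly $f_\mu(x)$ is nondecreasing in $\mu$. Finally, $F_\mu(x)$ is jointly convex in $(x,\mu)$, so $G$ is convex on $[0,\infty)$ with $G(0)=0$. This gives $\kappa G(\mu/\kappa)\le G(\mu)$.

(b) The first inequality follows from (4). By concavity of the square root, for every $\mu'>0$,

$$F_{\mu'}(x+z)\le F_\mu(x)+\langle\nabla F_\mu(x),z\rangle+\frac{S_\mu(x)}2\big(|z|^2+\mu'^2-\mu^2\big). \tag{5}$$

Taking $\mu'=\mu$ and minimizing the right-hand side over $z$, we get

$$|\nabla F_\mu(x)|^2\le2S_\mu(x)f_\mu(x)\le4f_\mu(x)^2/\mu^2.$$

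Inserting the first two inequalities into (5) yields the third.

(c) The upper bound follows from (b). For the lower bound, (a) and (5) give

$$4G(\mu)\le G(4\mu)\le f_{4\mu}(x)\le2G(\mu)+\tfrac{15}2\mu^2S_\mu(x).$$

(d) If $f_\mu(y)\le LG(\mu)$, convexity gives $f_\mu\big(x^\circ+\frac{y-x^\circ}{L-1}\big)\le2G(\mu)$. ∎

We start with $\mu_0:=3F(x_0)$, which lies in $[3F_*,6F_*]$ by (3). Then $G(\mu_0)\ge\mu_0-F_*$ and $f_{\mu_0}(x_0)\le\mu_0+F_*\le2(\mu_0-F_*)$. Consequently,

$$x_0\in K_{\mu_0},\qquad G(\mu_0)\ge F_*. \tag{6}$$

For $\mu_k:=\mu_0\kappa^{-k}$, Lemma 2(a) shows that

$$x\in K_{\mu_k}\ \Longrightarrow\ F(x)-F_*\le f_{\mu_k}(x)\le2\mu_k\le12\kappa^{-k}F_*. \tag{7}$$

### 3.2 The shape of the sets $K_\mu$

The set $K_\mu$ can be much longer than $\mu$. The next lemma shows that this happens in at most one direction, which can be computed from any point of the set.

**Lemma 3.** *Let $C_0:=15000$. Given $x\in K_\mu$, one can compute deterministically, with $O(nd)$ operations, a unit vector $v$ such that every point of $K_\mu$ is within distance $C_0\mu$ of the line $x+\mathbb Rv$.*

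*Proof.* Write $G=G(\mu)$, $r_i=r_i^\mu(x)$, $s_i=w_i/r_i$ and $S=\sum_is_i$. Let $u_i$ be the unit vector in the direction of $x-a_i$, chosen arbitrarily if $x=a_i$. By weighted selection, find the largest $\bar r\in\{r_1,\dots,r_n\}$ such that

$$S':=\sum_{i:\,r_i\ge\bar r}s_i\ge\frac S{96}.$$

Let $v$ be the vector given by Lemma 1 for $H:=\sum_{i:\,r_i\ge\bar r}s_i(\mathrm{Id}-u_iu_i^T)$.

Let $\delta:=\max\{|h|:x+h\in K_\mu\}$, attained at $h_1$. If $\delta\le130\mu$, every direction has the required property. Assume that $\delta>130\mu$.

For $x+h\in K_\mu$ consider the vectors $p_i=(x-a_i,\mu)$ and $q_i=(x+h-a_i,\mu)$ of $\mathbb R^{d+1}$, and put $\Delta_i(h):=|p_i|+|q_i|-|p_i+q_i|\ge0$. Then

$$\sum_iw_i\Delta_i(h)=f_\mu(x)+f_\mu(x+h)-2f_\mu(x+\tfrac h2)\le2G. \tag{8}$$

*Step 1: $\bar r\ge\delta/130$.* The point $x+h_1/2$ belongs to $K_\mu$. With $\tilde r_i:=r_i^\mu(x+h_1/2)$, Lemma 2(c) gives

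$$\sum_i\frac{w_i}{\tilde r_i}\ge\frac G{4\mu^2},\qquad S\le\frac{4G}{\mu^2}.$$

We bound the contribution of two groups of indices to the first sum.

- If $r_i<\delta/130$, then $\tilde r_i\ge\delta/2-r_i\ge64r_i$. These indices contribute at most $S/64\le G/(16\mu^2)$.
- If $\tilde r_i\le\delta/4$, then $\Delta_i(h_1)\ge\delta-2\tilde r_i\ge\delta/2$. By (8), these indices have total weight at most $4G/\delta$. Since $\tilde r_i\ge\mu$, they contribute at most $4G/(\delta\mu)\le G/(16\mu^2)$.

The remaining indices contribute at least $G/(8\mu^2)$. They satisfy $r_i\ge\delta/130$ and $r_i\le\tilde r_i+\delta/2\le3\tilde r_i$. Therefore

$$\sum_{i:\,r_i\ge\delta/130}s_i\ge\frac G{24\mu^2}\ge\frac S{96},$$

and the maximality of $\bar r$ proves the claim.

*Step 2: a bound on $H$.* Let $x+h\in K_\mu$. We have

$$\Delta_i(h)=\frac{2\big(|p_i||q_i|-\langle p_i,q_i\rangle\big)}{|p_i|+|q_i|+|p_i+q_i|}\ge\frac{|p_i|^2|q_i|^2-\langle p_i,q_i\rangle^2}{2|p_i||q_i|\,(|p_i|+|q_i|)}.$$

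The last numerator equals $r_i^2|h|^2-\langle x-a_i,h\rangle^2$, which is at least $r_i^2(|h|^2-\langle u_i,h\rangle^2)$. If $r_i\ge\bar r$, then $|q_i|\le r_i+\delta\le131r_i$ by Step 1. For these indices,

$$\Delta_i(h)\ge\frac{|h|^2-\langle u_i,h\rangle^2}{2\cdot131\cdot132\,r_i}.$$

By (8) we obtain $\langle h,Hh\rangle\le Q:=70000\,G$. The choice $h=h_1$ gives $\lambda_{\min}(H)\le Q/\delta^2$, so $\langle v,Hv\rangle\le2Q/\delta^2$.

*Step 3: the distance to the line.* Write $h=tv+z$ with $z\perp v$, so that $|t|,|z|\le\delta$. As $H$ is positive semidefinite,

$$\langle z,Hz\rangle\le2\langle h,Hh\rangle+2t^2\langle v,Hv\rangle\le6Q.$$

Bessel's inequality gives $\langle u_i,z\rangle^2+|z|^2\langle u_i,v\rangle^2\le|z|^2$. Hence

$$S'|z|^2\le\langle z,Hz\rangle+|z|^2\langle v,Hv\rangle\le8Q.$$

By Lemma 2(c), $S'\ge G/(384\mu^2)$. Thus $|z|^2\le8\cdot70000\cdot384\,\mu^2\le C_0^2\mu^2$. ∎

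### 3.3 One update of the smoothing parameter

Throughout this subsection let $\kappa\ge2$, $x\in K_\mu$ and $\nu:=\mu/\kappa$, and let $v$ be given by Lemma 3. Our aim is to find a point of $K_\nu$. We use the computable quantities

$$E:=\mu^2S_\mu(x),\quad\rho:=2C_0\kappa\mu,\quad B:=36C_0^2\kappa^3E,\quad\theta:=\frac E{32\kappa^2B},\quad P:=\frac{4320B}{\theta^2}.$$

Note that $\theta^{-1}=1152\,C_0^2\kappa^5$. Lemma 2(a) and (c) give

$$B\ge9C_0^2\kappa^3G(\mu),\qquad E\le4\kappa^2G(\nu). \tag{9}$$

The restriction of $F_\nu$ to the line is

$$\psi(t):=F_\nu(x+tv)=\sum_iw_i\psi_i(t),\qquad\psi_i(t)=\sqrt{(t-\alpha_i)^2+\beta_i^2},$$

where $\alpha_i=\langle a_i-x,v\rangle$ and $\beta_i=(|x-a_i|^2-\alpha_i^2+\nu^2)^{1/2}\ge\nu$. These coefficients are computed with $O(nd)$ operations. Afterwards, an evaluation of $\psi$ or $\psi'$ costs $O(n)$.

Consider the compact interval

$$J:=\{t:\psi(t)\le\psi(0)+B\},\qquad\ell:=|J|.$$

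It contains every $t$ with $f_\mu(x+tv)\le B$. In particular it contains $[-\mu,\mu]$, by Lemma 2(b) and (9). Using also $f_\nu(x)\le2G(\mu)\le B$ and (3), we obtain

$$0<\psi-F_*\le2B\ \text{ on }J,\qquad2\mu\le\ell\le4(B+F_*). \tag{10}$$

For $0<\sigma<1$ let $J_\sigma$ be $J$ shrunk about its midpoint by the factor $1-\sigma$. Its points are at distance at least $\sigma\ell/2$ from both ends of $J$. Convexity and (10) therefore give

$$|\psi'|\le\frac{4B}{\sigma\ell}\quad\text{on }J_\sigma. \tag{11}$$

We call a compact interval $I=[t_-,t_+]$ *admissible* if

$$J_\theta\subseteq I\qquad\text{and}\qquad|I|\max_I|\psi'|\le P.$$

Such intervals are computed in Subsections 3.4 and 3.5. For now we fix one, put $\lambda:=|I|$, and consider the cylinder

$$\Omega:=\{x+tv+z:\ t\in I,\ z\perp v,\ |z|\le\rho\}.$$

**Lemma 4.** *One has $\min_\Omega f_\nu\le\frac54G(\nu)$.*

*Proof.* Let $x'=x+t'v+z'$, with $z'\perp v$, minimize $F_\nu$. By Lemma 2(a), $f_\mu(x')\le\kappa^2G(\nu)\le\kappa G(\mu)$. By Lemma 2(d), $x'=(\kappa-1)y-(\kappa-2)x^\circ$ for some $y,x^\circ\in K_\mu$. Lemma 3 then gives $|z'|\le\rho$. By Lemma 2(b) and (9),

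$$f_\mu(x+t'v)\le(1+2C_0\kappa)^2\kappa G(\mu)\le B,$$

so $t'\in J$. Let $t_J$ be the midpoint of $J$. Since $(1-\theta)t'+\theta t_J\in J_\theta$, the point $(1-\theta)x'+\theta(x+t_Jv)$ belongs to $\Omega$. By convexity, (10) and (9), the value of $f_\nu$ at this point is at most

$$G(\nu)+2\theta B=G(\nu)+\frac E{16\kappa^2}\le\tfrac54G(\nu).\qquad∎$$

We measure displacements and derivatives in the mutually dual norms adapted to $\Omega$,

$$\|tv+z\|^2:=\frac{t^2}{\lambda^2}+\frac{|z|^2}{\rho^2},\qquad\|tv+z\|_*^2=\lambda^2t^2+\rho^2|z|^2\qquad(z\perp v).$$

In particular, $\|g\|_*\le\lambda|\langle g,v\rangle|+\rho|g|$ for every $g\in\mathbb R^d$. Put $y_-:=x+t_-v$, $\omega:=1+\rho/\nu$, $g_i:=\nabla r_i^\nu$ and

$$c_i:=\lambda\big(\psi_i'(t_+)-\psi_i'(t_-)\big)+\frac{\nu^2}{\psi_i(t_-)}>0.$$

The number $c_i$ is computed from the two ends of the axis of $\Omega$. The next lemma shows that it controls the variation of $g_i$ on the whole cylinder.

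**Lemma 5.** *For all $i$ and all $y\in\Omega$ one has $\|g_i(y)-g_i(y_-)\|_*\le14\omega^2c_i$. Moreover, $\sum_iw_ic_i\le6P$ and $\|\nabla F_\nu(y_-)\|_*\le4\omega P$.*

*Proof.* Fix $i$ and omit this index from $a_i,\alpha_i,\beta_i,c_i,g_i$. Let $y=y_t+z$, where $y_t=x+tv$, $t\in I$, $z\perp v$ and $|z|\le\rho$. Put

$$r:=r_i^\nu(y_t),\quad r_-:=r_i^\nu(y_-),\quad\hat r:=r_i^\nu(y),\quad V:=\psi_i'(t_+)-\psi_i'(t_-),$$

so that $c=\lambda V+\nu^2/r_-$. The gradient $g(y)$ consists of the first $d$ coordinates of the unit vector $e(y):=(y-a,\nu)/r_i^\nu(y)$.

We first move along the axis. By monotonicity of $\psi_i'$,

$$\lambda|\langle g(y_t)-g(y_-),v\rangle|\le\lambda V\le c. \tag{12}$$

Nonzero vectors $p,q$ satisfy

$$\Big\langle\frac p{|p|}-\frac q{|q|},\,p-q\Big\rangle=\frac{|p|+|q|}2\,\Big|\frac p{|p|}-\frac q{|q|}\Big|^2.$$

For $p=(y_t-a,\nu)$ and $q=(y_--a,\nu)$ the left-hand side is at most $\lambda V$. Hence

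$$\nu|e(y_t)-e(y_-)|\le\sqrt{2\lambda V\,\nu^2/r_-}\le c.$$

Looking separately at the first $d$ coordinates and at the last one, we get

$$\rho|g(y_t)-g(y_-)|\le\omega c,\qquad\frac{\nu^2}r\le2c. \tag{13}$$

We next move across the cylinder. The inequality $\big|\frac p{|p|}-\frac q{|q|}\big|\le\frac{2|p-q|}{|p|}$ and (13) give

$$\rho|g(y)-g(y_t)|\le\frac{2\rho^2}r\le4\omega^2c. \tag{14}$$

Since $\beta\ge\nu$, we have $|\hat r^2-r^2|\le2\beta\rho+\rho^2\le\omega^2\beta\nu$. Together with $|t-\alpha|\le\hat r$, this yields

$$\lambda|\langle g(y)-g(y_t),v\rangle|=\lambda|t-\alpha|\,\frac{|\hat r^2-r^2|}{\hat r\,r\,(\hat r+r)}\le\omega^2\,\frac{\lambda\beta\nu}{r^2}. \tag{15}$$

Choose a subinterval of $I$ of length $\min\{\lambda,r\}$ containing $t$. On it $\psi_i\le2r$, and hence $\psi_i''=\beta^2/\psi_i^3\ge\beta^2/(8r^3)$. Thus

$$V\ge\min\{\lambda,r\}\,\frac{\beta^2}{8r^3}.$$

If $\lambda\ge r$, it follows that $\lambda\beta\nu/r^2\le\lambda\beta^2/r^2\le8\lambda V\le8c$. If $\lambda<r$, it follows with (13) that

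$$\frac{\lambda\beta\nu}{r^2}=\Big(\frac{\lambda^2\beta^2}{r^3}\cdot\frac{\nu^2}r\Big)^{1/2}\le(8\lambda V\cdot2c)^{1/2}\le4c.$$

In both cases (15) is at most $8\omega^2c$. Adding (12), the first inequality of (13), (14) and (15) proves the first assertion.

As $I$ is admissible and meets $J$, (10) gives $f_\nu(y_-)\le2B+P\le2P$. By Lemma 2(b),

$$\sum_iw_ic_i=\lambda\big(\psi'(t_+)-\psi'(t_-)\big)+\nu^2S_\nu(y_-)\le2P+4P,$$

and $\|\nabla F_\nu(y_-)\|_*\le P+4P\rho/\nu\le4\omega P$. ∎

Let $\bar c:=\sum_iw_ic_i$, draw an index $i$ with probability $w_ic_i/\bar c$, and put

$$\hat g(y):=\nabla F_\nu(y_-)+\frac{\bar c}{c_i}\big(g_i(y)-g_i(y_-)\big).$$

This is an unbiased estimate of $\nabla F_\nu(y)$. By Lemma 5, both $\hat g$ and $\nabla F_\nu$ have dual norm at most $M:=88\omega^2P$ on $\Omega$. The set $\Omega$ lies in the $\|\cdot\|$-ball of radius $\sqrt2$ around $y_-$.

By the *corrector* we mean the method in (2), applied to $F_\nu$ on $\Omega$ in the norm $\|\cdot\|$, started at $y_-$ and run for

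$$T:=\big\lceil128\,\kappa^6M^2/E^2\big\rceil$$

steps. The *exact* corrector uses $\nabla F_\nu$, and the *sampled* corrector uses $\hat g$. A projection onto $\Omega$ clips $t$ to $I$ and $z$ to the ball of radius $\rho$, at cost $O(d)$. Since $\omega=O(\kappa^2)$ and $P=O(\kappa^{13}E)$, we have $T=O(\kappa^{40})$.

**Lemma 6.** *The exact corrector returns a point of $K_\nu$ and uses $O(\kappa^{40}nd)$ operations. The sampled corrector returns a point of $K_\nu$ with probability at least $1-1/\kappa$ and uses $O(nd+\kappa^{40}(d+\ln n))$ operations.*

*Proof.* By (2) and (9), the output $\bar y\in\Omega$ satisfies

$$\mathbb E\,f_\nu(\bar y)-\min_\Omega f_\nu\le\frac{\sqrt2\,M}{\sqrt T}\le\frac E{8\kappa^3}\le\frac{G(\nu)}{2\kappa}.$$

So $f_\nu(\bar y)\le\min_\Omega f_\nu+G(\nu)/2$ holds surely in the exact case. In the sampled case it holds with probability at least $1-1/\kappa$, by Markov's inequality. By Lemma 4 it implies $\bar y\in K_\nu$.

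An exact gradient costs $O(nd)$. In the sampled case we compute $\nabla F_\nu(y_-)$ and the partial sums of the $w_ic_i$ once. Each step then costs $O(\ln n)$ for drawing $i$ by binary search and $O(d)$ for the remaining work. ∎

### 3.4 The deterministic algorithm

Here we take $\kappa=2$, so that $\theta$ is an absolute constant. An admissible interval is found by the following *bisection search*, which receives a guess $s_0>0$ for $\ell$.

Starting from $s=s_0$, double $s$ until neither $s$ nor $-s$ belongs to $J$. Then bisect $[-s,0]$ and $[0,s]$ simultaneously, keeping the inner ends $\tilde t_-\le0\le\tilde t_+$ in $J$ and the outer ends outside $J$. Stop when the common length of the two brackets is at most $\theta(\tilde t_+-\tilde t_-)/8$. Return the interval $I$ obtained by shrinking $[\tilde t_-,\tilde t_+]$ about its midpoint by the factor $1-3\theta/4$.

The ends of $I$ are within $\theta\ell/8$ of those of $J_{3\theta/4}$. Hence $J_\theta\subseteq I\subseteq J_{\theta/2}$. By (11), $|I|\max_I|\psi'|\le8B/\theta\le P$, so $I$ is admissible. Also $\ell/2\le|I|\le\ell$.

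The doubling ends with $s\le\max\{s_0,2\ell\}$, and the bisection ends at the latest when the brackets have length at most $\theta\ell/16$. The search therefore uses

$$O\big(1+|\ln(\ell/s_0)|\big) \tag{16}$$

evaluations of $\psi$. The complete scheme reads as follows.

$$\boxed{\begin{aligned}
&\text{Initialization:}&&x_0=\textstyle\sum_iw_ia_i,\quad\mu_0=3F(x_0),\quad\lambda_{-1}=\mu_0\\
&\text{For }k\ge0:&&\mu_{k+1}=\mu_k/2,\\
&&&\text{compute }v\text{ from }(x_k,\mu_k)\text{ by Lemma 3},\\
&&&\text{compute }I\text{ by the bisection search with guess }\lambda_{k-1},\quad\lambda_k=|I|,\\
&&&x_{k+1}=\text{output of the exact corrector}
\end{aligned}}\tag{A1}$$

**Theorem 1.** *Let $0<\varepsilon\le1/2$ and $N=\lceil\log_2(12/\varepsilon)\rceil$. Algorithm (A1) computes a point $x_N$ with $F(x_N)\le(1+\varepsilon)F_*$ using $O(nd\ln\frac1\varepsilon)$ operations.*

*Proof.* By (6), Lemma 6 and induction, $x_k\in K_{\mu_k}$ for all $k$. The accuracy follows from (7). Apart from the bisection search, each iteration costs $O(nd)$. It remains to show that the searches use $O(N)$ evaluations in total.

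Let $\ell_k$ be the length of $J$ in iteration $k$. We claim that $\ell_{k+1}\le C\ell_k$ for an absolute constant $C\ge1$.

By Lemma 3, each point of $K_{\mu_k}$ is within $C_0\mu_k$ of some point $x_k+tv$. By Lemma 2(b) and (9),

$$f_{\mu_k}(x_k+tv)\le2(1+C_0)^2G(\mu_k)\le B,$$

so $t\in J$. With (10) we obtain

$$\operatorname{diam}K_{\mu_k}\le\ell_k+2C_0\mu_k\le(1+C_0)\ell_k.$$

On the segment corresponding to $J$ in iteration $k+1$, (10) and Lemma 2(c) give $f_{\mu_{k+2}}=O(G(\mu_{k+1}))$. By Lemma 2(a), $f_{\mu_k}\le16f_{\mu_{k+2}}=O(G(\mu_k))$ there. Lemma 2(d) now gives $\ell_{k+1}=O(\operatorname{diam}K_{\mu_k})$, which proves the claim.

By (10), $2\mu_0\le\ell_0=O(\mu_0)$ and $\ell_{N-1}\ge2^{2-N}\mu_0$. Consequently,

$$\sum_{k=1}^{N-1}\Big|\ln\frac{\ell_k}{\ell_{k-1}}\Big|\le2N\ln C+\ln\frac{\ell_0}{\ell_{N-1}}=O(N).$$

Since $\lambda_{-1}=\mu_0$ and $\ell_k/2\le\lambda_k\le\ell_k$, the conclusion follows from (16). ∎

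### 3.5 The randomized algorithm with linear running time

We now take $\kappa:=2n^{1/64}$. The sampled corrector then costs $O(nd)$. Bisection would spend at least of order $n\ln n$ operations, which is too much when $d$ is small. We replace it by a search in the range of $\psi'$, a continuous function which increases strictly from $\psi'(-\infty)=-1$ to $\psi'(+\infty)=1$.

Put $\eta:=\theta/12$ and $\tau_j:=\eta^j$. We construct closed intervals $I_j$, starting with $I_{-1}=I_0=\mathbb R$, such that

$$\{|\psi'|\le\tau_j\}\subseteq I_j\subseteq\{|\psi'|\le3\tau_j\}. \tag{17}$$

**Lemma 7.** *For $j\ge0$, an interval $I_{j+1}$ satisfying (17) can be computed from $I_j$ with $O(n)$ expected operations.*

*Proof.* Let $b_-<b_+$ be the ends of $I_j$, possibly infinite. By (17), $\psi'(b_-)\le-\tau_j$, $\psi'(b_+)\ge\tau_j$ and $D:=\psi'(b_+)-\psi'(b_-)\le6\tau_j$.

Draw $i$ with probability $w_i(\psi_i'(b_+)-\psi_i'(b_-))/D$. Then draw $s$ uniformly from $(\psi_i'(b_-),\psi_i'(b_+))$ and set

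$$\xi:=(\psi_i')^{-1}(s)=\alpha_i+\frac{\beta_is}{\sqrt{1-s^2}}.$$

On $I_j$, the distribution function of $\xi$ is $U(t):=(\psi'(t)-\psi'(b_-))/D$. Hence $U(\xi)$ is uniform on $(0,1)$.

Take $m:=\lceil144/\eta^2\rceil=O(\kappa^{10})$ independent samples and sort them as $\xi_{(1)}\le\dots\le\xi_{(m)}$. The uniform order statistic $U(\xi_{(l)})$ has mean $l/(m+1)$ and variance at most $1/(4m)$. Put

$$q_\pm:=\frac{\pm2\tau_{j+1}-\psi'(b_-)}D\in(0,1),$$

and choose ranks $l_\pm$ with $|l_\pm/(m+1)-q_\pm|\le1/(m+1)\le\eta/12$. By Chebyshev's inequality, with probability at least $1/2$ both inequalities $|U(\xi_{(l_\pm)})-q_\pm|\le\eta/6$ hold. In that case

$$|\psi'(\xi_{(l_\pm)})\mp2\tau_{j+1}|\le\tau_{j+1}.$$

We test these last two inequalities by evaluating $\psi'$, and repeat the experiment until they hold. Then $I_{j+1}:=[\xi_{(l_-)},\xi_{(l_+)}]$ satisfies (17). Each attempt costs $O(n+m\ln(nm))=O(n)$. ∎

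In iteration $k$, the *quantile search* computes $I_1,I_2,\dots$ up to the first index $j\ge1$ with $\tau_j|I_j|\le B$, and returns

$$I:=I_{j-2}\cap[-5B/\tau_j,\ 5B/\tau_j].$$

If there is no such index $j\le k+1$, the whole algorithm stops and reports failure.

**Lemma 8.** *If $\mu=\mu_k$ and $x\in K_\mu$, then the quantile search does not report failure and returns an admissible interval.*

*Proof.* Suppose that $l\ge0$ and $\tau_l|I_l|>B$. The interval $I_l$ contains the minimizer of $\psi$, so it has a subinterval of length $B/(3\tau_l)$ containing this minimizer. By (17), $\psi\le\min\psi+B$ on that subinterval, which therefore lies in $J$. Thus

$$\tau_l|I_l|>B\ \Longrightarrow\ \ell\ge\frac B{3\tau_l}. \tag{18}$$

By (9), Lemma 2(a) and (6), $B\ge G(\mu_k)\ge\kappa^{-2k}F_*$. With (10), the conclusion of (18) implies

$$\tau_l\ge\frac B{12(B+F_*)}\ge\frac{\kappa^{-2k}}{24}.$$

As $\eta<1/(24\kappa^2)$, this is false for $l=k+1$. So the search ends at some $j\le k+1$.

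Outside $I_j$, the function $\psi$ grows with slope at least $\tau_j$ as one moves away from $I_j$. By (10),

$$\ell\le|I_j|+4B/\tau_j\le5B/\tau_j.$$

Since $0\in J$, we get $J\subseteq[-5B/\tau_j,5B/\tau_j]$. By (11), and by (18) with $l=j-1$, we have $|\psi'|\le12\tau_{j-1}/\theta=\tau_{j-2}$ on $J_\theta$. Hence $J_\theta\subseteq I$. Finally,

$$|I|\max_I|\psi'|\le\frac{10B}{\tau_j}\cdot3\tau_{j-2}=\frac{30B}{\eta^2}=P.\qquad∎$$

For the target accuracy $n^{-\gamma}$ we obtain the following scheme.

$$\boxed{\begin{aligned}
&\text{Initialization:}&&x_0=\textstyle\sum_iw_ia_i,\quad\mu_0=3F(x_0),\\
&&&\kappa=2n^{1/64},\quad N=\lceil64\gamma\rceil+4\\
&\text{For }0\le k<N:&&\mu_{k+1}=\mu_k/\kappa,\\
&&&\text{compute }v\text{ from }(x_k,\mu_k)\text{ by Lemma 3},\\
&&&\text{compute }I\text{ by the quantile search},\\
&&&\text{run the sampled corrector }2N\text{ times independently},\\
&&&x_{k+1}=\text{the output with the smallest value of }F_{\mu_{k+1}}
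\end{aligned}}\tag{A2}$$

**Theorem 2.** *Let $\gamma\ge1$. Algorithm (A2) uses $O(\gamma^2nd)$ operations in expectation. With probability at least $1-n^{-\gamma}$ it returns a point $x_N$ with $F(x_N)\le(1+n^{-\gamma})F_*$.*

*Proof.* Condition on the first $k$ iterations and suppose that $x_k\in K_{\mu_k}$. By Lemma 8 the interval $I$ is admissible. By Lemma 6, except with probability $\kappa^{-2N}$, one of the $2N$ outputs lies in $K_{\mu_{k+1}}$. The selected output then lies there as well.

Together with (6), this shows that $x_N\in K_{\mu_N}$ except with probability at most $N\kappa^{-2N}\le\kappa^{-N}$. Since $\kappa^N\ge16n^\gamma$, the failure probability is as claimed, and the accuracy follows from (7).

The following costs do not depend on whether earlier iterations succeeded. Computing $v$ and the coefficients of $\psi$ takes $O(nd)$ operations. The quantile search has at most $N$ rounds, each of expected cost $O(n)$ by Lemma 7. Each corrector run, including the evaluation of its output, costs

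$$O\big(nd+n^{5/8}(d+\ln n)\big)=O(nd).$$

An iteration therefore has expected cost $O(Nnd)$, and the total is $O(N^2nd)=O(\gamma^2nd)$. ∎

## 4 Optimality of the running time

At low accuracy the problem can be solved without reading the whole input [5]. A standard hidden-entry argument shows that this is impossible once $\varepsilon$ is below a small multiple of $1/n$.

**Theorem 3.** *Let $n\ge4$ be even, $d\ge2$ and $\varepsilon\le1/(10n)$. Suppose that a randomized algorithm reads at most $Q$ input coordinates and, on every instance with equal weights, returns a point $x$ with $F(x)\le(1+\varepsilon)F_*$ with probability at least $2/3$. Then $Q\ge n(d-1)/6$.*

*Proof.* Let $e_1,\dots,e_d$ be the standard basis. Place $n/2$ points at $0$ and $n/2$ points at $e_1$. Choose one of the points and an index $j\in\{2,\dots,d\}$ uniformly at random, and add $e_j$ to that point.

Suppose that the modified point belongs to the second group. Then

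$$nF(x)=\big(\tfrac n2-1\big)\big(|x|+|x-e_1|\big)+\big(|x|+|x-e_1-e_j|\big).$$

By the triangle inequality, $0$ is optimal and $nF_*=\frac n2-1+\sqrt2\le0.61\,n$. Put $u=(e_1+e_j)/\sqrt2$. Since $|x-e_1|\ge1-\langle x,e_1\rangle$ and $|x-e_1-e_j|\ge\sqrt2-\langle x,u\rangle$, we get

$$n\big(F(x)-F_*\big)\ge2|x|-\langle x,e_1+u\rangle\ge\Big(2-\sqrt{2+\sqrt2}\Big)|x|\ge0.15\,|x|.$$

A correct output therefore satisfies $|x|\le0.061/0.15<1/2$. By symmetry, if the modified point belongs to the first group, a correct output satisfies $|x-e_1|<1/2$. Thus a correct output identifies the group.

Fix the random choices of the algorithm and consider its run on the unmodified input. The modified entry is among those read in this run with probability at most $Q/(n(d-1))$. Otherwise the algorithm returns the same point as on the unmodified input, and this fixed point is correct for at most half of the modifications. Averaging over the random choices gives

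$$\frac23\le\frac12+\frac Q{n(d-1)}.\qquad∎$$

An algorithm with success probability at least $3/4$ and expected cost $Q$ can be stopped after $12Q$ operations, and it still succeeds with probability at least $2/3$. Theorems 2 and 3 therefore show that, for every fixed $\gamma>1$ and all $d\ge2$, the randomized complexity of $(P)$ at relative accuracy $n^{-\gamma}$ is $\Theta(nd)$.

These results concern arithmetic complexity. The absolute constants are very large and have not been optimized. We do not know whether linear time at polynomial accuracy can be achieved deterministically.
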